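\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}[1]{{\rm e}^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{flushright}
Claude. Autonomous unpublished manuscript
\end{flushright}
\vspace{.4cm}

\begin{center}
{\Large \bf Fractionally charged solitons and the\\[2mm]
dynamics of the Calogero-Sutherland gas}
\end{center}

\begin{abstract}
We prove that every local disturbance of the ground state of the
infinite quantum Calogero-Sutherland (CS) gas, at any coupling
$\theta>0$, separates into supersonic solitons of charge $1$ and
subsonic solitons of charge $-1/\theta$. On the ballistic scale, and
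away from the two sound velocities, the counting statistics converge to
those of these point charges plus independent ground state noise. The
solitons carry all of the energy.
\end{abstract}

The Calogero-Sutherland (CS) gas consists of quantum particles in one
dimension with an inverse square pair potential \cite{C,Su}. It is a
standard example of fractionalization. Its eigenstates can be labeled by
particles and holes, and a hole has charge $-1/\theta$, where $\theta$ is
the coupling and charge means particle number \cite{Ha,LPS}. The model is
closely tied to random matrices and has been proposed as a description of
the edge of a fractional quantum Hall liquid \cite{AW,W}.

Bettelheim, Abanov and Wiegmann \cite{BAW} predicted that the dynamics of
the gas makes these charges visible in space: a localized pulse should
break up into a train of solitons with quantized, possibly fractional,
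charge (see also \cite{W}). The evidence comes from hydrodynamic
approximations and their numerical solution \cite{Po,BAW,PGSM}, and from
the exact ground state two-point functions \cite{Ha,LPS}. We know of no
derivation from the many-body Schr\"odinger equation. In this letter we
give one, on the ballistic scale, for all $\theta>0$ and all local
disturbances [Eqs.\ \eqref{species}--\eqref{energy} below]. The
disturbance need not be weak or slowly varying, and it may excite both
Fermi points and the whole Fermi sea. We do not pass to a chiral or other
effective field theory. The proof rests on two exact equations for the
Fourier modes of a marked particle [Eqs.\ \eqref{b1} and \eqref{b2}], and
on a bound for the density which makes their nonlinear terms small
uniformly in the particle number.

The closest rigorous results known to us concern the classical
Benjamin-Ono equation, for which soliton resolution was recently proved by
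Gassot, G\'erard and Miller \cite{GGM} using G\'erard's explicit formula
\cite{G}. As in their work, the soliton velocities will be read off from
the spectrum of a Lax operator. Ours is a Cherednik operator \cite{Ch,Op},
and its description in terms of density modes is close to the one of
Nazarov and Sklyanin \cite{NS} and Sergeev and Veselov \cite{SV}. From
random matrix theory we borrow the use of loop equations, both for local
density bounds \cite{BMP} and for Gaussian fluctuations \cite{J}. These
methods were developed for equilibrium measures, and here they are applied
to time dependent quantum states.

\medskip

We begin with the model and the precise result. Consider $N$ particles on
a circle of length $2\pi N$ (other densities follow by scaling), and put
$\eps=1/N$, $z_j=\ee{\ii\eps x_j}$ and $D_j=-\ii\partial/\partial x_j$. The
Hamiltonian is
\begin{equation}
H_N=\sum_{j=1}^N D_j^2+\sum_{j<l}
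\frac{\theta(\theta-1)\,\eps^2}{2\sin^2(\eps(x_j-x_l)/2)} ,
\end{equation}
in Sutherland's self-adjoint realization, with ground state
$\Delta=\prod_{j<l}|z_j-z_l|^\theta$. We write wave functions as $\Delta F$
and regard $F$ as an element of the space $\cH$ of symmetric functions with
norm $\|F\|^2=\E|F|^2$. Here $\E$ is the average with weight $\Delta^2$, the
circular ensemble with $\beta=2\theta$. Let $H$ be $H_N$ minus its ground
state energy, and let $P=\sum_jD_j$. The Jack Laurent polynomials
$J_\lambda(z)$, with integers $\lambda_1\geq\dots\geq\lambda_N$ of either
sign, form an orthogonal eigenbasis. In terms of
\begin{equation}
v_j=2\eps\lambda_j+v_j^0,\qquad v_j^0=\theta\eps(N+1-2j),
\end{equation}
the eigenvalues of $P$ and $H$ are $\sum_jv_j/2$ and
$\sum_j[v_j^2-(v_j^0)^2]/4$. The $v_j^0$ fill the interval $[-c,c]$, where
$c=\theta$ is the velocity of sound.

Wave numbers in sums always run over $\eps\Z$. For a periodic function
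$h(x)=\eps\sum_k\hat h(k)\ee{\ii kx}$ we set
\[
p_k=\sum_j\ee{\ii kx_j},\qquad X(h)=\eps\sum_{k\neq0}\hat h(k)\,p_k ,
\]
so that $X(h)$ is $\sum_jh(x_j)$ minus its ground state mean. A Schwartz
function $h(x)=\int\hat h(k)\ee{\ii kx}\dd k$ is identified with its
periodization, which has the same $\hat h$. A {\em local polynomial} is a
polynomial in finitely many $X(h_i)$ with $\hat h_i\in C_c^\infty$, where
the $h_i$ and the coefficients do not depend on $N$. A {\em local state} is
a sequence $\Phi$ of vectors in $\cH$, one for each $N$, such that
$\limsup_N\|\Phi-\Phi'\|$ can be made arbitrarily small by a local
polynomial $\Phi'$. We will see that every bounded continuous function of
finitely many $X(h_i)$, with $h_i$ real Schwartz functions, is a local
state. An example is $\ee{\ii X(h)}$, which is produced by an instantaneous
pulse of an external potential of arbitrary strength. We write
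$\Phi_t=\ee{-\ii tH}\Phi$ and $f_t(x)=f(x/t)$, and $\ell_f$ denotes the
affine function which agrees with $f$ at $\pm c$.

Our result is the following. {\em Let $\theta>0$, and let $\Phi$ be a local
state with $\|\Phi\|\to1$. Then there are a real random variable $P_\infty$
and a random, at most countable family of charges $q_n$ and velocities
$\xi_n$, where for each $n$
\begin{equation}
\label{species}
\mbox{either}\quad q_n=1,\ |\xi_n|>c,\qquad\mbox{or}\quad
q_n=-1/\theta,\ |\xi_n|<c ,
\end{equation}
such that for all real Schwartz functions $f$ and all real $s$
\begin{equation}
\label{main}
\lim_{t\to\infty}\lim_{N\to\infty}\la\Phi_t,\ee{\ii sX(f_t)}\Phi_t\ra
=\ee{-\gamma^2s^2/2}\;{\bf E}\,\ee{\ii sQ_\infty(f)} .
\end{equation}
Here $\gamma^2=\theta^{-1}\int|\kappa||\hat f(\kappa)|^2\dd\kappa$, and
${\bf E}$ is the average over the random data in
\begin{equation}
\label{Qinf}
Q_\infty(f)=\sum_nq_n\,(f-\ell_f)(\xi_n)+\frac{f(c)-f(-c)}{c}\,P_\infty .
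\end{equation}
Moreover, in the state $\Phi$ and as $N\to\infty$,
\begin{equation}
\label{energy}
(H,P)\longrightarrow\Bigl(\frac14\sum_nq_n(\xi_n^2-c^2),\,P_\infty\Bigr)
\quad\mbox{in distribution.}
\end{equation}
Both series converge absolutely with probability one.}

If $f(\pm c)=0$, then $Q_\infty(f)$ is simply $\sum_nq_nf(\xi_n)$. A
measurement of the density at a late time $t$ thus finds the charges $q_n$
at the positions $\xi_nt+o(t)$. They appear on top of an independent
Gaussian noise which is the same as in the ground state. By Eq.\
\eqref{energy}, no energy remains in sound waves.

\medskip

For the proof we first introduce a marked particle. Let $\sigma_{jl}$
exchange $x_j$ and $x_l$, put $\sigma_j=\sigma_{j,j+1}$, and let $\cF_K$ be
the span of the Laurent monomials $z^\nu$ with $\eps\sum_j|\nu_j|\leq K$.
The Cherednik operators are
\[
C_j=D_j+\frac{\theta\eps}{2}\sum_{l\neq j}
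\Bigl[\frac{z_j+z_l}{z_j-z_l}(1-\sigma_{jl})+\sgn(l-j)\,\sigma_{jl}\Bigr] .
\]
We use the following standard facts \cite{Ch,Op}. The $C_j$ commute,
preserve $\cF_K$, and are symmetric for the weight $\Delta^2$. They obey
$C_j\sigma_j-\sigma_jC_{j+1}=\theta\eps$, and $\sigma_j$ commutes with the
other $C_l$. Each joint eigenvalue of $(2C_j)_j$ in $\cF_K$ is a permutation
of $(v_j)_j$ for some $\lambda$ with $\eps\sum_j|\lambda_j|\leq K$.
Symmetric functions of the $2C_j$ commute with all permutations and act on
$J_\lambda$ by their value at $(v_j)_j$. We define the conserved quantities
\[
Q(\varphi)=\sum_j\bigl[\varphi(2C_j)-\varphi(v_j^0)\bigr] .
\]
Then $Q(1)=0$, $Q(v)=2P$ and $Q(v^2)=4H$. The last formula extends $H$ to
non-symmetric functions.

Let $\cK$ be the space of functions symmetric in $x_2,\dots,x_N$, with norm
$\|\Psi\|^2=N\,\E|\Psi|^2$. The map $T\Psi=\sum_j\sigma_{1j}\Psi$, where
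$\sigma_{11}=1$, sends $\cK$ to $\cH$, and its adjoint $T^*$ is the
inclusion. We set
\[
V=2C_1+\theta\eps,\qquad \nabla=D_1T^*=\tfrac12(V-c)T^* .
\]
Then $H=\nabla^*\nabla$ on $\cH$. The operators $V$, $T$, $\nabla$ and their
adjoints commute with $H$ and preserve $\cF_K$. On $\cF_K$ the spectrum of
$V$ lies in $I=[-2K-c,2K+c]$, and since $\sum_j|v_j-v_j^0|\leq2K$ there,
\begin{equation}
\label{bounds}
\|Q(\varphi)\|\leq2K\max_I|\varphi'|,\qquad
\|\nabla\|=\|\nabla^*\|\leq C(1+K)\qquad\mbox{on }\cF_K .
\end{equation}
Constants $C$ never depend on $N$, nor on the parameters $t$, $x$, $y$,
$\delta$ used below. They may depend on $\theta$, on fixed test functions
and local polynomials, and on $K$ unless this dependence is displayed.

We next derive the exact equations. Let $S_k$ be multiplication by
$\ee{\ii kx_1}$ on $\cK$, and $S=S_\eps=z_1$. The definition of $C_1$ gives
$[C_1,S]=\eps S+\theta\eps\sum_{l>1}\sigma_{1l}S$. If $C_j'$ are the
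Cherednik operators for the ordering $2,\dots,N,1$ of the particles, the
same computation gives $C_1'S=S(C_1+\eps)$ and $C_j'S=SC_j$ for $j>1$ (this
is the raising relation of \cite{KS}). As $\sum_jC_j'^2=\sum_jC_j^2$, we get
\[
[V,S]=2\eps(1-\theta)S+2\theta\eps\,T^*TS,\qquad
[H,S]=\eps S\bigl(V+(1-\theta)\eps\bigr).
\]
With $b_k=TS_k$, iteration yields for $k>0$
\begin{align}
\label{VS}
[V,S_k]&=2(1-\theta)kS_k+2\theta\eps\sum_{0<m\leq k}S_{k-m}T^*b_m ,\\
\nonumber
[H,S_k]&=kS_kV+(1-\theta)k^2S_k+2\theta\eps\sum_{0<m<k}(k-m)S_{k-m}T^*b_m .
\end{align}
For a sequence $\psi=(\psi_k)_{k>0}$ we write
$(p*\psi)_k=\eps\sum_{0<m<k}p_{k-m}\psi_m$ and
\[
W\psi=2(1-\theta)k\psi+2\theta\,p*\psi,\qquad
W'\psi=(1-\theta)k^2\psi+2\theta\bigl[k(p*\psi)-p*(k\psi)\bigr].
\]
We apply $T$ to the two commutators and use $TS_kT^*=p_k$, $\eps p_0=1$ and
$TV=2\nabla^*+cT$. The result is
\begin{align}
\label{b1}
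b_k(V+c)&=2\nabla^*S_k-(Wb)_k ,\\
\label{b2}
Hb_k-b_kH&=k\,b_kV+(W'b)_k .
\end{align}
These are our basic identities. Let $Y_k=b_k\nabla=\sum_j\ee{\ii kx_j}D_j$,
for $k$ of either sign. Multiplying Eq.\ \eqref{b1} by $T^*$ on the right
gives the loop equation
\begin{equation}
\label{loop}
c\,p_k+(1-\theta)k\,p_k+\theta\,(p*p)_k=Y_{-k}^*-Y_k\qquad(k>0).
\end{equation}

One more identity relates $V$ to the velocities $v_j$; it is a finite $N$
version of a formula in \cite{NS}. For large $|w|$ put
$G_j=2\theta\eps(w-\theta\eps-2C_j)^{-1}$. Then
$G_j\sigma_j-\sigma_jG_{j+1}=G_jG_{j+1}$. This shows that the $N$ terms of
the sum in $\prod_j(1+G_j)=1+\sum_jG_j\prod_{l<j}(1+G_l)$ all have the same
matrix elements between symmetric functions. Hence
\begin{equation}
\label{res}
\bigl[1+2\theta\eps\,T(w-V)^{-1}T^*\bigr]J_\lambda
=\prod_j\frac{w-v_j+\theta\eps}{w-v_j-\theta\eps}\;J_\lambda .
\end{equation}
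Expanding the resolvent twice around $V=c$, the operator on the left becomes
\[
\frac{w+c}{w-c}+\frac{2\theta\eps}{(w-c)^2}
\bigl[2P+4\nabla^*(w-V)^{-1}\nabla\bigr] .
\]
For $\lambda=0$ the product telescopes to $(w+c)/(w-c)$. On $\cF_K$, and for
$|w|=2K+c+1$, it is this value times
$1+2\theta\eps\,Q(1/(w-v))+O(\eps^2)$, as one sees by taking logarithms. We
compare the two sides, use $(w^2-c^2)/(w-v)=w+v+(v^2-c^2)/(w-v)$, and apply
Cauchy's formula. This gives, for entire $\varphi$,
\begin{equation}
\label{spec}
4\nabla^*\varphi(V)\nabla=Q\bigl((v^2-c^2)\varphi\bigr)+O(\eps)
\qquad\mbox{on }\cF_K\cap\cH .
\end{equation}
The error is uniform over functions $\varphi$ with a common bound on that
circle.

\medskip

We turn to the density bound. Let $\zeta=x-\ii y$ with $y>0$. To a sequence
$\psi$ we attach the generating function
$\psi(\zeta)=\eps\sum_{k>0}\ee{-\ii k\zeta}\psi_k$. For the sequence $p$ this
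is
\[
r=r(\zeta)=\sum_ju(x_j),\qquad
u(x')=\frac{\eps\,\ee{\ii\eps(x'-\zeta)}}{1-\ee{\ii\eps(x'-\zeta)}} ,
\]
and $p*\psi$ has the generating function $r\psi$. Put $U=\sum_ju(x_j)D_j$
and $\bar U=\sum_j\bar u(x_j)D_j$. We claim that {\em for every smooth
$F\in\cH$}
\begin{equation}
\label{local}
\|rF\|\leq C\bigl(y^{-1}+y^{-3/2}\bigr)\|F\|
+C\min\bigl\{\|UF\|+\|\bar UF\|,\ y^{-1/2}\|\nabla F\|\bigr\} .
\end{equation}
Indeed, $\rho={\rm Re}\,u+\eps/2$ is a positive multiple of the Poisson
kernel, and
\[
|u|\leq\frac1y,\qquad
|u|^2=\frac{2\eps\rho}{\ee{2\eps y}-1}\leq\frac\rho y,\qquad
|u'|=\frac{\eps\rho}{\sinh\eps y}\leq\frac\rho y .
\]
So $\omega=1+{\rm Re}\,r=\frac12+\sum_j\rho(x_j)$ is at least $\frac12$, and
both $\sum_j|u(x_j)|^2$ and $\sum_j|u'(x_j)|$ are at most $\omega/y$. In
terms of generating functions Eq.\ \eqref{loop} reads
\[
\theta\,r(1+r)-\ii(1-\theta)\sum_ju'(x_j)=\bar U^*-U .
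\]
We apply this to $F$, pair with $rF$, and take the real part. Since
$|\bar Ur|\leq\omega/y^2$, we obtain
\[
\E\,\omega\Bigl(\theta|r|^2-\frac{|1-\theta||r|}{y}-\frac1{y^2}\Bigr)|F|^2
\leq\E\,|rF|\bigl(|UF|+|\bar UF|\bigr).
\]
The bracket is at least $\theta|r|^2/2$ unless $|r|\leq C/y$, and in that
case $\omega\leq1+C/y$. Therefore
\[
\frac\theta2\,\E\,\omega|rF|^2\leq C(y^{-2}+y^{-3})\|F\|^2
+\E\,|rF|\bigl(|UF|+|\bar UF|\bigr).
\]
The Cauchy-Schwarz inequality now gives the first bound in Eq.\
\eqref{local}. It also gives the second, because $|UF|^2$ and $|\bar UF|^2$
are pointwise at most $(\omega/y)\sum_j|D_jF|^2$.

Eq.\ \eqref{local} has two consequences. The first concerns general test
functions. For periodic $h$ let $[h]_t=\sum_{j=0}^7t^{j-1}\|h^{(j)}\|_{L^1}$.
We have
\begin{gather*}
1=\ee{-kt}\sum_{j=0}^6\frac{(kt)^j}{j!}
+\int_0^t\frac{k^7y^6}{6!}\,\ee{-ky}\dd y ,\\
\eps\sum_{k>0}\hat h(k)(\ii k)^j\ee{-ky}\psi_k
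=\frac1{2\pi}\int_0^{2\pi N}h^{(j)}(x)\,\psi(x-\ii y)\,\dd x .
\end{gather*}
Together these show that, in any norm,
\begin{equation}
\label{recon}
\Bigl\|\eps\sum_{k>0}\hat h(k)\psi_k\Bigr\|\leq
C\,t\,[h]_t\sup_{x,\;0<y\leq t}(y/t)^6\,\|\psi(x-\ii y)\| .
\end{equation}
Let $X_+(h)$ be the part of $X(h)$ with $k>0$. For $F\in\cF_K\cap\cH$ and
$t\geq1$, Eqs.\ \eqref{bounds}, \eqref{local} and \eqref{recon} give
\begin{equation}
\label{X}
\|X_+(h)F\|\leq C(1+K)\,t^{1/2}[h]_t\,\|F\| .
\end{equation}
The same holds for $X(h)=X_+(h)+\overline{X_+(\bar h)}$.

The second consequence is that $W$ and $W'$ are small at long wavelengths.
For $0<\delta\leq1$ put $\|\psi\|_\delta^2=\eps\sum_{0<k\leq\delta}\|\psi_k\|^2$.
Let all $\psi_k$ lie in $\cF_K\cap\cH$. To estimate $\|p*\psi\|_\delta$ we
may set $\psi_k=0$ for $k>\delta$. We apply Eq.\ \eqref{local} to
$F=\psi(x-\ii/\delta)$ and integrate the square over $x$. Parseval's
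formula gives $\|p*\psi\|_\delta\leq C(1+K)\delta^{1/2}\|\psi\|_\delta$, so
that
\begin{equation}
\label{W}
\|W\psi\|_\delta\leq C\delta^{1/2}\|\psi\|_\delta,\qquad
\|W'\psi\|_\delta\leq C\delta^{3/2}\|\psi\|_\delta .
\end{equation}
It also follows that
\begin{equation}
\label{emb}
\Bigl\|\eps\sum_{0<k\leq\delta}S_{-k}T^*\psi_k\Bigr\|^2
=\|\psi\|_\delta^2+2\,{\rm Re}\,\la\psi,p*\psi\ra_\delta
\leq C(1+K)\|\psi\|_\delta^2 .
\end{equation}
If $\Psi\in\cF_K\cap\cK$, then $b_k\Psi\in\cF_{K+1}$ for $0<k\leq1$, and Eq.\
\eqref{emb} implies by duality
\begin{equation}
\label{bb}
\|b\Psi\|_\delta\leq C(1+K)^{1/2}\|\Psi\| .
\end{equation}
If $\hat h$ is supported in a fixed bounded set, we can cut this set into
unit intervals and use that the $S_k$ are unitary. Then Eq.\ \eqref{emb}
gives, for the norm in $\cK$ and $F\in\cF_K\cap\cH$,
\begin{equation}
\label{L2}
\|h(x_1)F\|^2\leq C\,\eps\sum_k|\hat h(k)|^2\,\|F\|^2 .
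\end{equation}

At this point we can justify what was said about local states. Killip and
Stoiciu \cite{KiS} proved that the point process $\{x_j\}$ of the circular
ensemble converges in distribution as $N\to\infty$, for every $\beta>0$. Its
intensity is constant, so $\E|X(h)|\leq C\|h\|_{L^1}$. Hence any finite set
of $X(h_i)$ with Schwartz $h_i$ converges jointly in distribution. For
$\hat h\in C_c^\infty$, repeated use of Eq.\ \eqref{X} gives
$\|X(h)^n\|\leq C^nn!$. Thus averages of local polynomials converge, and
{\em inner products of local states converge as $N\to\infty$}, also when a
factor $\ee{\ii sX(f_t)}$ is inserted. For $\hat h_i\in C_c^\infty$ the
limiting joint law has an exponential moment, so polynomials are dense in
its $L^2$ space. Bounded continuous functions of such $X(h_i)$ are therefore
local states. The same follows for Schwartz $h_i$ by approximation in $L^1$.

\medskip

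With these estimates we can solve Eqs.\ \eqref{b1} and \eqref{b2} for small
$k$. Let $\Phi\in\cF_K$ be a local polynomial and $\Psi=\nabla\Phi$. We will
show that, {\em for every polynomial $\varphi$,
\begin{equation}
\label{prop}
\delta^{-1/2}\,\Bigl\|\ee{\ii tH}b_k\,\ee{-\ii tH}\varphi(V)\Psi
-\tfrac12Q\bigl((v-c)\,\ee{\ii ktv}\varphi\bigr)\Phi\Bigr\|_\delta
\longrightarrow0
\end{equation}
if first $N\to\infty$ and then $\delta\to0$, with $t\geq0$ and $\delta t$
bounded.}

The vector $\Psi$ is a finite sum of terms $h(x_1)F$, where $F$ is a local
polynomial and $\hat h\in C_c^\infty$. The function $(\ee{\ii kx}-1)h$ is
$O(k)$ in each Schwartz seminorm, so Eqs.\ \eqref{X} and \eqref{L2} give
\begin{equation}
\label{init}
\|(S_k-1)\Psi\|+\|(Y_k-P)\Phi\|\leq Ck\qquad(0<k\leq1).
\end{equation}
For a function $\chi$ put $\chi^\flat(v)=[\chi(v)-\chi(-c)]/(v+c)$, and let
$\varphi_k=\ee{\ii ktv}\varphi$. We use Eq.\ \eqref{b2} to differentiate
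$\ee{\ii\tau H}b_k\ee{-\ii\tau H}\ee{\ii k(t-\tau)V}$ in $\tau$, integrate
from $0$ to $t$, and insert Eq.\ \eqref{b1} in the boundary term at
$\tau=0$. This gives
\begin{equation}
\label{duh}
\ee{\ii tH}b_k\,\ee{-\ii tH}\varphi(V)\Psi
=\varphi_k(-c)\,Y_k\Phi+2\nabla^*S_k\,\varphi_k^\flat(V)\Psi+R_k ,
\end{equation}
where
\[
R_k=-(Wb)_k\,\varphi_k^\flat(V)\Psi+\ii\int_0^t\ee{\ii\tau H}(W'b)_k\,
\ee{-\ii\tau H}\ee{\ii k(t-\tau)V}\varphi(V)\Psi\,\dd\tau .
\]
In $R_k$ the function of $V$ itself depends on $k$. This is handled as
follows. If $L$ is a linear map from functions to sequences, then
$\chi_k=\chi_0+\int_0^k\partial_l\chi_l\,\dd l$ shows that the sequence
$(L\chi_k)_k$ has norm at most
$\|L\chi_0\|_\delta+\int_0^\delta\|L\partial_l\chi_l\|_\delta\,\dd l$. Write
$|\chi|_j$ for the $C^j$ norm on $I$, and let $\Lambda=1+\delta t$. Then
$|\chi^\flat|_j\leq C|\chi|_{j+1}$. For $\chi_l=\ee{\ii l\tau v}\varphi$ with
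$0\leq l\leq\delta$ and $0\leq\tau\leq t$ we have
$\delta|\partial_l\chi_l|_j\leq C\Lambda^{j+1}|\varphi|_j$. With Eq.\
\eqref{W} we conclude:
\begin{equation}
\label{boot}
\begin{gathered}
\mbox{if}\quad\|b\,\ee{-\ii\tau H}\chi(V)\Psi\|_\delta\leq M|\chi|_j\quad
\mbox{for all smooth $\chi$ and }0\leq\tau\leq t,\\
\mbox{then}\quad\|R\|_\delta\leq CM\delta^{1/2}\Lambda^{j+2}|\varphi|_{j+1}
\quad\mbox{for all smooth }\varphi .
\end{gathered}
\end{equation}
By Eq.\ \eqref{bb} the hypothesis holds with $j=0$ and $M=C$. The first two
terms on the right of Eq.\ \eqref{duh} have norm at most
$C\Lambda|\varphi|_1$ for each $k\leq\delta$. Therefore
\begin{equation}
\label{apriori}
\|b\,\ee{-\ii tH}\varphi(V)\Psi\|_\delta\leq
C\delta^{1/2}\Lambda^2|\varphi|_1\qquad(0<\delta\leq1,\ t\geq0).
\end{equation}
We can now use Eq.\ \eqref{boot} a second time, with $j=1$ and
$M=C\delta^{1/2}\Lambda^2$. This yields
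$\|R\|_\delta\leq C\delta\Lambda^5|\varphi|_2$, which is negligible in Eq.\
\eqref{prop}.

It remains to remove $S_k$ from Eq.\ \eqref{duh}. Eqs.\ \eqref{VS} and
\eqref{emb}, together with Eq.\ \eqref{apriori} at $t=0$, give
$\|[V,S_k]V^n\Psi\|\leq C_nk^{1/2}$. By Eq.\ \eqref{init} and induction,
$\|(S_k-1)V^n\Psi\|\leq C_nk^{1/2}$. For bounded $kt$ the $\varphi_k^\flat$
lie in a compact subset of $C(I)$. Polynomial approximation then shows that
$(S_k-1)\varphi_k^\flat(V)\Psi\to0$ as $\delta\to0$, uniformly in $N$ and
$k\leq\delta$. We may thus replace $S_k$ by $1$ and $Y_k$ by $P$. By Eq.\
\eqref{spec} and $Q(1)=0$,
\[
\varphi_k(-c)P+2\nabla^*\varphi_k^\flat(V)\nabla
=\tfrac12Q\bigl((v-c)\varphi_k\bigr)+O(\eps),
\]
and Eq.\ \eqref{prop} is proved.

Negative wave numbers are covered by the reflection $x_j\to-x_j$. It
preserves $H$ and the class of local polynomials, and it maps $Y_k$ to
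$-Y_{-k}$ and $Q(\varphi(v))$ to $Q(\varphi(-v))$. For $\varphi=1$ we
therefore have, in the sense of Eq.\ \eqref{prop} and for both signs of $k$,
\begin{equation}
\label{Y}
\ee{\ii tH}Y_k\Phi_t\approx
\tfrac12Q\bigl((v-c\,\sgn\,k)\,\ee{\ii ktv}\bigr)\Phi .
\end{equation}
We also have, for all $\delta>0$ and $t\geq0$,
\begin{equation}
\label{tail}
\eps\sum_{0<|k|\leq\delta}\|Y_k\Phi_t\|\leq C\delta\,(1+\delta+\delta t)^2 .
\end{equation}
For $\delta\leq1$ this follows from Eq.\ \eqref{apriori}. For $\delta>1$ it
follows from Eq.\ \eqref{bb}, applied to $S_n\nabla\Phi_t\in\cF_{K+n}$ for
the integers $0\leq n\leq\delta$. Now $\|U\Phi_t\|+\|\bar U\Phi_t\|$ is at
most $\eps\sum_{k\neq0}\ee{-|k|y}\|Y_k\Phi_t\|$. Hence the first bound in
Eq.\ \eqref{local} gives
\begin{equation}
\label{opt}
\|r(x-\ii y)\Phi_t\|\leq\frac Cy\Bigl(1+\frac{1+t}{y}\Bigr)^2
\qquad(y>0,\ t\geq0).
\end{equation}

\medskip

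Our next step is to show that the conserved quantities preserve locality.
The {\em width} of $X(h)$ or $h(x_1)$ is the maximum of $|k|$ on the support
of $\hat h$. We add widths in a product and take their maximum in a sum. Let
$\cA_K$ consist of the sequences in $\cF_K\cap\cH$ which can be
approximated, in the seminorm $\limsup_N\|\cdot\|$, by local polynomials of
width less than $K$. Define $\cB_K$ in the same way from sequences in
$\cF_K\cap\cK$, using finite sums of terms $h(x_1)F$ of width less than $K$,
with $\hat h\in C_c^\infty$ and $F$ a local polynomial. We claim that {\em
for smooth $\varphi$}
\begin{equation}
\label{stable}
Q(\varphi)\cA_K\subset\cA_{K'}\qquad\mbox{for all }K'>K .
\end{equation}
In the proof we need not distinguish the product of two periodizations from
the periodization of the product, since the difference is $O(N^{-\infty})$
with all derivatives.

We first check that $V\cB_K\subset\cB_K$. As $V$ is bounded on $\cF_K$, it
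is enough to consider one term $h(x_1)F$. By Eq.\ \eqref{L2} we may assume
that $\hat h$ is supported in $k>0$ or in $k<0$. In the first case Eq.\
\eqref{VS} gives
\[
Vh(x_1)F=h(x_1)(2\nabla F+cF)-2\ii(1-\theta)h'(x_1)F
+2\theta\eps^2\!\!\sum_{l\geq0,\,m>0}\!\!\hat h(l+m)\,\ee{\ii lx_1}p_mF .
\]
Only the double sum needs attention. Its part with $l=0$ has norm
$O(\eps N^{1/2})$. On the closed quadrant we write
$\hat h(l+m)=\sum_a\hat h_a(l)\hat g_a(m)$, using a fine partition of unity
and Fourier series. The factors are in $C_c^\infty$, their widths add up to
at most the width of $h$ plus an arbitrarily small number, and the products
of their $C^j$ norms are summable for each $j$. By Eqs.\ \eqref{X} and
\eqref{L2} the series can be truncated with an error that is uniformly
small. In each remaining term we replace the sharp cutoffs $l>0$ and $m>0$
by smooth ones on the scale $1/t$. The same two estimates bound the cost by
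$O(t^{-1/2})$, and the result has the required form. For $\hat h$ supported
in $k<0$ the argument is the same, starting from the adjoint of Eq.\
\eqref{VS}. There the endpoint of the sum contributes $-2c\,h(x_1)F$.

Now let $\Phi$ be a local polynomial of width less than $K$, and let
$\varphi$ be a polynomial. Then $\varphi(V)\nabla\Phi\in\cB_K$. Choose
$\hat h\in C_c^\infty(0,\delta)$ with $\int\hat h=1$ and
$|\hat h|\leq C/\delta$. The operator $Th(x_1)=\eps\sum_k\hat h(k)b_k$ is
bounded on $\cF_K$ uniformly in $N$ by Eq.\ \eqref{bb}, and so it maps
$\cB_K$ into $\cA_{K+\delta}$. By Eq.\ \eqref{prop} at $t=0$, the vector
$Th(x_1)\varphi(V)\nabla\Phi$ approximates $\frac12Q((v-c)\varphi)\Phi$ as
$\delta\to0$. Since $Q(1)=0$, this covers $Q(\varphi)\Phi$ for every
polynomial $\varphi$. Eq.\ \eqref{bounds} extends the result to smooth
$\varphi$ and to all of $\cA_K$, which proves Eq.\ \eqref{stable}.

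By iteration, every polynomial in the $Q(\varphi)$ maps $\cA_K$ into
$\cA_{K+1}$. So does $\ee{-\ii tH}$, because $H$ is bounded on $\cF_K$. In
particular $\Phi_t$ is a local state whenever $\Phi$ is, and the inner limit
in Eq.\ \eqref{main} exists.

\medskip

We are now ready to compute the counting statistics. Fix a real Schwartz
function $f$, let $N\geq t\geq1$, and write $X=X(f_t)$. By Eq.\ \eqref{loop}
and its complex conjugate,
\begin{equation}
\label{split}
X=A+A^*-Z,\qquad
A=-\frac\eps c\sum_k\sgn(k)\,t\hat f(tk)\,Y_k=\sum_j\alpha(x_j)D_j ,
\end{equation}
where the last equality defines $\alpha$, and $Z$ is the function
\[
Z=\frac{2\eps}{c}\,{\rm Re}\sum_{k>0}t\hat f(tk)
\bigl[(1-\theta)k\,p_k+\theta\,(p*p)_k\bigr].
\]
Let $\Phi$ and $\Phi'$ be local polynomials. Below, $o(1)$ refers to the
limit $N\to\infty$ followed by $t\to\infty$. We need three estimates.

Firstly, $\E|Z\Phi'_t\Phi_t|=O(1/t)$. Indeed, Eqs.\ \eqref{recon} and
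\eqref{opt} give $\|X_+(h)\Phi_t\|\leq C[h]_t$, which controls the linear
term since $[(f_t)']_t=O(1/t)$. For the quadratic term we use Eq.\
\eqref{recon} with $\psi=p*p$ and the seminorm $\E|\,\cdot\,\Phi_t'\Phi_t|$.
Here $[f_t]_t\leq C$, and Eq.\ \eqref{opt} gives
$\E|r^2\Phi_t'\Phi_t|\leq Ct^{-2}(t/y)^6$ for $y\leq t$.

Secondly, the commutator $[A,X]$ is multiplication by
\[
\frac\eps c\sum_k|k|\,|t\hat f(tk)|^2+X\bigl(-\ii\alpha\,(f_t)'\bigr).
\]
The sum tends to $\gamma^2$ as $N\to\infty$. Since
$|\alpha^{(j)}|\leq C_jt^{-j}$, we have $[\alpha\,(f_t)']_t=O(1/t)$. Thus
$[A,X]\Phi_t=\gamma^2\Phi_t+o(1)$.

Thirdly,
\[
A\Phi_t=\ee{-\ii tH}Q(g)\Phi+o(1),\qquad
g(v)=\frac{f(v)}2-\frac{v}{2c}\int\sgn(\kappa)\hat f(\kappa)\,
\ee{\ii\kappa v}\dd\kappa .
\]
For the modes $|k|\leq\kappa_0/t$ in $A$ we use Eq.\ \eqref{Y}, and the
resulting Riemann sums converge in $C^1(I)$. By Eq.\ \eqref{tail} and the
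rapid decay of $\hat f$, the remaining modes contribute an amount which
vanishes as $\kappa_0\to\infty$, uniformly in $N$ and $t$. Note that the
integral in $g$ is purely imaginary. Hence $Q(g)+Q(g)^*=Q(f)$.

Put $\Gamma_s(\Phi',\Phi)=\ee{\gamma^2s^2/2}\la\Phi_t',\ee{\ii sX}\Phi_t\ra$.
We differentiate in $s$, insert Eq.\ \eqref{split}, and move $A$ to the
right and $A^*$ to the left. The commutator cancels the derivative of the
Gaussian factor, and the three estimates give
\[
\Gamma_s(\Phi',\Phi)=\la\Phi',\Phi\ra+\ii\int_0^s
\bigl[\Gamma_{s'}(Q(g)\Phi',\Phi)+\Gamma_{s'}(\Phi',Q(g)\Phi)\bigr]\dd s'
+o(1).
\]
All displayed terms are uniformly bounded forms on each $\cF_K$. The
relation therefore extends to $\Phi',\Phi\in\cA_K$, for every $K$, and by
Eq.\ \eqref{stable} it can be iterated. After $n$ steps the remainder is at
most $C^n/n!+o(1)$ for fixed $s$. Since $Q(g)$ commutes with its adjoint, the
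resulting series is that of the exponential of $\ii sQ(f)$. We obtain
\begin{equation}
\label{char}
\la\Phi_t,\ee{\ii sX(f_t)}\Phi_t\ra
=\ee{-\gamma^2s^2/2}\la\Phi,\ee{\ii sQ(f)}\Phi\ra+o(1).
\end{equation}

\medskip

It remains to find the limit of $Q(f)$. We still take $\Phi\in\cF_K$ to be a
local polynomial, with $\|\Phi\|\to1$, and we regard $\lambda$ as random,
with the probabilities given by the expansion of $\Phi$ in the $J_\lambda$.
By Eq.\ \eqref{res} there are positive measures $\mu_\lambda$ on $I$ with
\[
4\nabla^*\varphi(V)\nabla J_\lambda
=\Bigl(\int\varphi\,\dd\mu_\lambda\Bigr)J_\lambda .
\]
The mass of $\mu_\lambda$ is four times the energy, so the pairs
$(P,\mu_\lambda)$ lie in a fixed weakly compact set. By Eqs.\ \eqref{spec}
and \eqref{stable}, the joint moments of $P$ and the
$\int v^n\dd\mu_\lambda$ are, up to vanishing errors, inner products of
local states. They therefore converge, and $(P,\mu_\lambda)$ converges in
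distribution to a pair $(P_\infty,\mu)$. For smooth $f$ we approximate
$(f-\ell_f)/(v^2-c^2)$ by polynomials in $C^1(I)$. Eqs.\ \eqref{bounds} and
\eqref{spec} then show that, uniformly in the $\lambda$ which occur, the
eigenvalue of $Q(f)$ is
\begin{equation}
\label{Qmu}
\int\frac{f-\ell_f}{v^2-c^2}\,\dd\mu_\lambda+\frac{f(c)-f(-c)}{c}\,P+o(1)
\qquad(N\to\infty).
\end{equation}

We claim that {\em away from $\pm c$ the measure $\mu$ equals
$\sum_nq_n(\xi_n^2-c^2)\delta_{\xi_n}$, with $q_n$ and $\xi_n$ as in Eq.\
\eqref{species}}. By Skorokhod's representation we may consider a sequence
of $\lambda$ with $\sum_j|\lambda_j|\leq KN$ and $\mu_\lambda\to\mu$. If
$f\in C_c^\infty$ is supported in $|v|>c$, the eigenvalue of $Q(f)$ is just
$\sum_jf(v_j)$. Suppose instead that $f$ is supported in $|v|<c$. For
$\eta N\leq j\leq(1-\eta)N$ we have $|\lambda_j|\leq K/\eta$. If $\eta>0$ is
small and $N$ is large, the other indices do not contribute, because the
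$v_j$ are ordered. As $v^0_{j-1}-v_j^0=2\theta\eps$, summation by parts
shows that the eigenvalue is
\[
\sum_j2\eps\lambda_jf'(v_j^0)+O(\eps)
=-\frac1\theta\sum_j(\lambda_j-\lambda_{j+1})f(v_j^0)+O(\eps).
\]
Comparing with Eq.\ \eqref{Qmu}, we see that $\mu/(v^2-c^2)$ is a vague
limit of counting measures on $|v|>c$, and $-1/\theta$ times such a limit on
$|v|<c$. A locally finite vague limit of counting measures is a counting
measure, which proves the claim.

We also claim that {\em almost surely $\mu$ has no atom at $\pm c$}. Let
$0\leq\chi\leq1$ be continuous and supported within $\delta$ of $-c$, with
$\chi(-c)=1$. Put $\Psi=\nabla\Phi$ and $\Theta=\chi(V)\Psi$, so that
${\bf E}\,\mu(\{-c\})\leq4\lim_N\la\Psi,\Theta\ra$. Eqs.\ \eqref{b1} and
\eqref{init} give, for $0<k\leq\delta$,
\[
2\la\Psi,\Theta\ra=\la\Phi,b_k(V+c)\Theta\ra+\la\Phi,(Wb\Theta)_k\ra
+O(\delta).
\]
We average over these $k$. Since $\|(V+c)\Theta\|\leq C\delta$, Eq.\
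\eqref{bb} shows that the first term contributes $O(\delta^{1/2})$, and so
does the part $2(1-\theta)k$ of $W$. For the convolution part we use
Parseval's formula at $y=1/\delta$ and let $r$ act on $\Phi$. With
$\psi=b\Theta$ this bounds its average by
\[
C\delta^{-1/2}\,\sup_x\|r(x-\ii/\delta)\Phi\|\;\|\psi\|_\delta
\leq C\delta^{1/2},
\]
where we used Eq.\ \eqref{opt} at $t=0$. Hence ${\bf E}\,\mu(\{-c\})=0$. By
Eq.\ \eqref{Qmu}, reflecting $\Phi$ replaces $\mu$ by its mirror image, so
there is no atom at $c$ either.

The two claims, together with Eqs.\ \eqref{char} and \eqref{Qmu}, prove
Eqs.\ \eqref{species}--\eqref{energy} for local polynomials. A general
normalized local state can be approximated by normalized local polynomials.
An error $\eta$ in norm changes the distribution of any observable by
$O(\eta)$ in total variation, at all times. The laws of $(P_\infty,\mu)$ for
the approximants thus converge in total variation. Their limit is again
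carried by finite measures of the form just found, and Eqs.\ \eqref{main}
and \eqref{energy} pass to the limit. This completes the proof.

\medskip

We end with two comments on the scope of the result. Firstly, the law of the
outgoing solitons is determined by the Jack expansion of the initial state,
and the order of limits in Eq.\ \eqref{main} ensures that they move in an
infinite gas. For the simplest disturbance $\Phi=X(h)$ this expansion was
computed in \cite{Ha,LPS}. For $\theta=3$, say, those formulas describe one
soliton of charge $1$ and three of charge $-1/3$, with continuously
distributed velocities. Our proof uses no such form factors, and this is why
it applies to arbitrary local states and to irrational $\theta$. Secondly,
Eq.\ \eqref{main} locates the charges to within $o(t)$ and counts velocities
with multiplicity. We have not determined the spatial profile of a single
soliton, nor shown that the velocities are always distinct. It would be of
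interest to see whether the Lorentzian profiles of the hydrodynamic theory
\cite{Po,W} can be recovered from Eqs.\ \eqref{b1} and \eqref{b2} at wave
numbers of order one.

\end{document}
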